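\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cI}{\mathscr{I}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cT}{\mathscr{T}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\title{On dual complexes in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

With a strict normal crossings divisor $D$ on a regular scheme one associates a finite cell complex $\Delta(D)$, its dual complex. It has a vertex for each irreducible component of $D$, and an $r$-simplex for each connected component of an intersection of $r+1$ of them. Suppose that $D$ is the inverse image of a closed subset $Z\subset X$ by a resolution of singularities $Y\to X$. The complex $\Delta(D)$ depends on $Y$, and the basic question of the subject is whether its homotopy type depends only on $X$ and $Z$.

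For varieties in characteristic $0$ the answer is positive. Results of this kind go back to Danilov \cite{Dan}. They were obtained from the weak factorisation theorem by Stepanov \cite{Ste} and, in greater generality, by Payne \cite{Pay} and by Arapura, Bakhtary and W{\l}odarczyk \cite{ABW}. Over a perfect field of any characteristic, Thuillier \cite{Thu} proved the invariance of the homotopy type for resolutions which are isomorphisms outside $Z$. Following Berkovich \cite{Ber}, he realised $\Delta(D)$ as a deformation retract of a space of valuations, the homotopy being supplied by the action of a torus on local coordinates. Kerz and Saito \cite{KS} went on to study quotient singularities over perfect fields, and showed in particular that the isolated ones have contractible dual complexes.

Neither method applies to a general scheme of mixed characteristic. Weak factorisation is not known there. As for the torus, it has nothing to act on: the prime $p$ cannot be moved, and a regular local ring such as $\Z_p[[z_1,\dots,z_n]]/(p-f)$, where $f$ is an arbitrary series of order at least $2$, need not have any toric description over a discrete valuation ring. Berkovich's retraction covers the special fibres of polystable models, but does not reach such rings.

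In this paper we answer the question for all Noetherian schemes. Let $X$ be any integral separated Noetherian scheme and $Z$ a closed subset. We prove that \emph{any two resolutions of $X$ on which $Z$ becomes a strict normal crossings divisor have homotopy equivalent dual complexes} (Theorem~\ref{thinv}). There is no hypothesis on the dimension, the residue fields or the ramification, and the resolutions need not be isomorphisms outside $Z$. No third resolution dominating the two given ones is assumed to exist. We also prove that \emph{the dual complex of any resolution of the quotient of a regular local ring by a finite group is contractible} (Theorem~\ref{thquot}). The action may be wild and the singularity need not be isolated. For surfaces, compare Lorenzini's theorem \cite{Lor} that the resolution graph of a wild quotient singularity is a tree.

Both results come from a local statement. The space of real semivaluations centred at the closed point of a regular local ring admits a decreasing deformation retraction onto the monomial ones (Theorem~\ref{thlocal}). In particular, the valuative link of every regular local ring of positive dimension is contractible (Corollary~\ref{corlink}). In dimension $2$ this link is the valuative tree of \cite{FJ}; see \cite{Fan} for the links of varieties over a field.

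To prove Theorem~\ref{thlocal}, we show that the space in question is a retract of a space of semivaluations on a polynomial ring of characteristic $p$ in infinitely many variables, where Berkovich's homotopy is available. The variables are the Witt coordinates of the $z_i$, as in Greenberg's construction \cite{Gre}. The passage from characteristic $p$ back to the given ring is by untilting, in the sense of Fargues and Fontaine \cite{FF}, Kedlaya \cite{Ked2} and Scholze \cite{Sch}. That a complete regular local ring is cut out by a distinguished element is a familiar remark in that theory (see \cite{BS}), and homotopies between spaces of seminorms on Witt rings were studied by Kedlaya \cite{Ked1}. The main point here is to lift a semivaluation to characteristic $p$ in a continuous way. We do so by showing that its \emph{generic} lift is independent of all choices.

\bigskip
\emph{Notation.}
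A semivaluation on a ring $R$ is a map $v\colon R\to[0,\infty]$ such that $v(0)=\infty$, $v(1)=0$, $v(ab)=v(a)+v(b)$ and $v(a+b)\geq\min(v(a),v(b))$. Its centre is the prime ideal $\{v>0\}$ and its support is $\{v=\infty\}$. The semivaluations form a compact Hausdorff space $V(R)$ for pointwise convergence, and we order them pointwise. We set $0\cdot\infty=0$.

Schemes are Noetherian and separated. For a scheme $X$, we let $V(X)$ be the compact Hausdorff space obtained by gluing the spaces $V(\cO(U))$, for $U$ in a finite affine open cover, along the closed subspaces $V(\cO(U\cap U'))$. It is functorial in $X$. For a coherent ideal $\cI$, we write $v(\cI)$ for the least value of $v$ on the stalk of $\cI$ at the centre of $v$. This is a continuous function of $v$. It is positive (resp.\ infinite) exactly when the centre (resp.\ the support) of $v$ lies in the zero locus of $\cI$. Thus the set of semivaluations whose centre lies in a given closed subset of $X$ is open. For an effective divisor $D$ we write $v(D)=v(\cO(-D))$. A resolution of an integral scheme $X$ is a proper birational morphism $Y\to X$ with $Y$ regular and integral.

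\section{Semivaluations on a regular local ring}\label{seclocal}

Let $(A,\m,k)$ be a regular local ring and $z_1,\dots,z_n$ a regular system of parameters. We first recall the monomial semivaluations (compare \cite{MN}).

\begin{lemma}\label{lemmono}
Every $g\in A$ is a finite sum $\sum_{I\in E}c_Iz^I$ with $c_I\in A^\times$. For $w\in[0,\infty]^n$, the formula
$$v_w(g)=\min_{I\in E}I\cdot w$$
defines a semivaluation, which depends continuously on $w$. It is the least semivaluation taking the value $w_i$ on $z_i$ for all $i$. If $w_i=0$ for $i>r$, then $v_w$ is the restriction of the semivaluation of $A_{(z_1,\dots,z_r)}$ attached in the same way to $(w_1,\dots,w_r)$.
\end{lemma}

\begin{proof}
By successive approximation, $g$ is the $\m$-adic sum of a series $\sum c_Iz^I$ whose coefficients are units or zero. The set $E$ of minimal exponents occurring in it is finite, by Dickson's lemma. Let $\mathfrak b$ be the ideal generated by the $z^I$ for $I\in E$. Then $g-\sum_{I\in E}c_Iz^I$ belongs to $\m\mathfrak b+\m^N$ for all $N$, hence to $\m\mathfrak b$. This gives the finite expression.

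Suppose that $Nw_i$ is a positive integer for all $i$. The ring $A[u_1,\dots,u_n]/(u_i^{Nw_i}-z_i)$ is regular local with parameters $u_i$, and the order of $g$ in this ring is $N\min_{I\in E}I\cdot w$. So for positive rational $w$, the formula is independent of the chosen expression and defines a semivaluation. The same then holds for all $w$, by continuity. Minimality is clear.

For the last assertion, group the terms of $g$ according to their exponents in $z_1,\dots,z_r$. Each resulting coefficient is a nonempty sum of unit multiples of distinct monomials in $z_{r+1},\dots,z_n$. It is therefore nonzero in the regular local ring $A/(z_1,\dots,z_r)$, that is, it is a unit of $A_{(z_1,\dots,z_r)}$.
\end{proof}

Let $V=\{v\in V(A)\,;\,v(\m)\geq1\}$. For $v\in V$, put $w(v)=(v(z_1),\dots,v(z_n))$. All the results of the paper rest on the following theorem.

\begin{theorem}\label{thlocal}
There exists a continuous map $H\colon V\times[0,\infty]\to V$ such that
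$$H(v,\infty)=v,\qquad H(v,0)=v_{w(v)},\qquad w(H(v,t))=w(v),\qquad H(v,t)\leq v$$
for all $v\in V$ and all $t\in[0,\infty]$.
\end{theorem}

The last inequality says that $H$ preserves every condition of the form $v(\mathfrak a)\leq C$. This is what will allow us to discard an arbitrary proper closed subset when we compare two resolutions.

\begin{corollary}\label{corlink}
Assume $n\geq1$. For any ideal $\mathfrak a\subseteq A$ and any $C\in[\ord_\m(\mathfrak a),\infty]$, the space $\{v\in V(A)\,;\,v(\m)=1,\ v(\mathfrak a)\leq C\}$ is contractible. In particular, the link $\{v\in V(A)\,;\,v(\m)=1\}$ is contractible.
\end{corollary}

\begin{proof}
The homotopy $H$ retracts this space onto the set of those $v_w$ for which $\min_iw_i=1$ and $v_w(\mathfrak a)\leq C$. Replacing each $w_i$ with $\min(w_i,t)$, and letting $t$ decrease from $\infty$ to $1$, contracts that set onto $\ord_\m$.
\end{proof}

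For polynomial rings, the homotopy we need is the one used by Berkovich \cite{Ber} and Thuillier \cite{Thu}. We use it in additive form. Let $P$ be a polynomial ring over $k$ in any family of variables $X=(X_e)$, and write $g(X+U)=\sum_I(\partial_Ig)(X)\,U^I$ for $g\in P$. For $\beta\in V(P)$ and a family $r=(r_e)$ of elements of $[0,\infty]$, set
\begin{equation}\label{eqball}
\beta_r(g)=\min_I\bigl(\beta(\partial_Ig)+I\cdot r\bigr).
\end{equation}

\begin{lemma}\label{lemball}
The map $\beta_r$ is a semivaluation, which depends continuously on $(\beta,r)$. One has $\beta_r\leq\beta$, with equality if all $r_e$ are infinite, and $\beta_r(X_e)=\min(\beta(X_e),r_e)$. If $r_e\leq\beta(X_e)$ for all $e$, then $\beta_r$ is the monomial semivaluation $\sum c_IX^I\mapsto\min_{c_I\neq0}I\cdot r$.
\end{lemma}

\begin{proof}
Extend $\beta$ to $P[U]$ by Gauss's lemma, giving $U_e$ the weight $r_e$. Then $\beta_r(g)$ is the value of $g(X+U)$. Only the last assertion is not evident from this and from \eqref{eqball}. Under its hypothesis, neither of the two mutually inverse substitutions $U\mapsto U\pm X$ decreases values, so both preserve them. Hence $g(X+U)$ and $g(U)$ have the same value.
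\end{proof}

If $v\in V$, then $\min(v(g),N)$ depends only on $g$ modulo $\m^N$. The ordered space $V$ is therefore unchanged when $A$ is replaced with its completion. If $k$ has characteristic $0$, this completion is $k[[z_1,\dots,z_n]]$, and for the same reason $V$ is the space of semivaluations of $k[z_1,\dots,z_n]$ which are $\geq1$ on the variables. In this case Theorem~\ref{thlocal} follows from Lemma~\ref{lemball}, on taking $r_i=v(z_i)+t$. The case of positive residue characteristic is the subject of \S\ref{secwitt}. We first draw the consequences.

\section{Applications to dual complexes}\label{secdual}

\subsection{Preliminaries}

The spaces in this section are locally compact and Hausdorff, and cohomology means sheaf cohomology. By a torsor we mean a torsor under a discrete group $\Gamma$, and by a local system, the twist of a $\Gamma$-module by such a torsor. On a finite cell complex, every locally constant sheaf of abelian groups is a local system.

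Let us call a continuous map $f\colon S\to S'$ an \emph{equivalence} if $f^*$ is an equivalence between the categories of $\Gamma$-torsors for every $\Gamma$, and if $H^*(S',\cL)\to H^*(S,f^*\cL)$ is bijective for every local system $\cL$. If $f$, $g$, $h$ are composable and if $gf$ and $hg$ are equivalences, then so are $f$, $g$ and $h$. A compact space is \emph{acyclic} if its map to a point is an equivalence.

\begin{lemma}\label{lemtop}
\begin{enumerate}
\item[(i)] A proper map with acyclic fibres is an equivalence. It also induces isomorphisms on the cohomology with compact supports of local systems.
\item[(ii)] A homotopy equivalence is an equivalence.
\item[(iii)] An equivalence between finite cell complexes is a homotopy equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f\colon S\to S'$ be as in (i) and let $E$ be a $\Gamma$-torsor on $S$. By proper base change, $f_*\Gamma=\Gamma$ and the stalks of $f_*E$ are nonempty. So $f_*E$ is a $\Gamma$-torsor, and $f_*$ is quasi-inverse to $f^*$. Proper base change also gives $Rf_*f^*\cL=\cL$, whence (i). Applying (i) to the projections $S\times[0,1]\to S$ yields (ii). In (iii), the map induces an equivalence of fundamental groupoids and isomorphisms on cohomology with all local coefficients, so that Whitehead's theorem applies.
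\end{proof}

\subsection{The skeleton}

Let $Y$ be a regular integral scheme and $D=\sum D_i$ a strict normal crossings divisor: at each point of $Y$, local equations of the components $D_i$ passing through that point form part of a regular system of parameters. A point of $\Delta(D)$ is a pair $(S,w)$, where $S$ is a connected component of $\bigcap_{i\in I}D_i$ for some nonempty set $I$, and $w=(w_i)_{i\in I}$ is a family of positive real numbers with sum $1$.

Let $L=\{v\in V(Y)\,;\,v(D)=1\}$. Define $\rho\colon L\to\Delta(D)$ by $\rho(v)=(S,(v(D_i))_{i\in I})$, where $I=\{i\,;\,v(D_i)>0\}$ and $S$ is the component which contains the centre of $v$. This map is continuous, as one sees on a finite cover of $Y$ by small enough affine open subsets. It has a section $s\colon\Delta(D)\to L$, which sends $(S,w)$ to the monomial valuation $v_w$ of the local ring of $Y$ at the generic point of $S$. By Lemma~\ref{lemmono}, the section $s$ is continuous and its image consists of valuations of the function field of $Y$.

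Fix a nonzero coherent ideal $\cJ$ on $Y$, and put
$$L_C=\{v\in L\,;\,v(\cJ)\leq C\}.$$
The function $v(\cJ)$ is finite, hence bounded, on the compact set $s(\Delta(D))$.

\begin{proposition}\label{propskel}
If $v(\cJ)<C$ on $s(\Delta(D))$, then $\rho\colon L_C\to\Delta(D)$ has acyclic fibres. Consequently $\rho\colon L_C\to\Delta(D)$ and $s\colon\Delta(D)\to L_C$ are equivalences.
\end{proposition}

\begin{proof}
Let $\Phi\subseteq L_C$ be the fibre above $(S,w)$, where we may suppose that $I=\{1,\dots,r\}$. The centres of the points of $\Phi$ lie in the integral scheme $S^\circ=S\setminus\bigcup_{i>r}D_i$, whose generic point we denote by $\eta_0$. For $T\subseteq S^\circ$, let $\Phi_T$ be the set of points of $\Phi$ with centre in $T$. Let $\cL$ be a local system on $\Phi$.

We first consider a single point $\eta\in S^\circ$. Complete local equations $z_1,\dots,z_r$ of $D_1,\dots,D_r$ to a regular system of parameters $z_1,\dots,z_{r+q}$ of $\cO_{Y,\eta}$. Set
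$$\overline\Omega=\{y\in[0,\infty]^q\,;\,v_{(w,y)}(\cJ)\leq C\},\qquad\Omega=\overline\Omega\cap(0,\infty]^q.$$
The set $\overline\Omega$ is compact and is stable under decreasing the coordinates. It contains a neighbourhood of $0$, by the hypothesis on $C$. The map
$$\Phi_\eta\longrightarrow\Omega,\qquad v\longmapsto(v(z_{r+1}),\dots,v(z_{r+q}))$$
is well defined and surjective, by the minimality of monomial semivaluations. It is proper, being obtained by base change from a map of compact spaces with target $\overline\Omega$. Its fibres are contractible, by Theorem~\ref{thlocal} applied after rescaling.

If $\eta=\eta_0$, then $q=0$, so that $\Phi_{\eta_0}$ is compact and contractible. Suppose now that $q>0$, and identify $[0,\infty]$ with $[0,1]$. The compact sets $\overline\Omega$ and $\overline\Omega\setminus\Omega$ are star-shaped about $0$, so $H^*_c(\Omega,M)=0$ for every abelian group $M$. Moreover $\Omega$ is contractible: having fixed $y^0\in\Omega$, one moves $y$ linearly to the coordinatewise minimum of $y$ and $y^0$, and then to $y^0$. By Lemma~\ref{lemtop}, the restriction of $\cL$ to $\Phi_\eta$ is constant, and
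\begin{equation}\label{eqvanish}
H^*_c(\Phi_\eta,\cL)=0\qquad\text{for }\eta\neq\eta_0.
\end{equation}

We claim that $H^*_c(\Phi_T,\cL)=0$ for every closed subset $T\subsetneq S^\circ$. By Noetherian induction, we may assume this known for the proper closed subsets of $T$. Let $\eta$ be a generic point of $T$. The space $\Phi_T\setminus\Phi_\eta$ is the filtered union of the open subsets $\Phi_{T'}$, where $T'$ ranges over the closed subsets of $T$ which do not contain $\eta$. Its cohomology with compact supports therefore vanishes. Hence $H^*_c(\Phi_T,\cL)=H^*_c(\Phi_\eta,\cL)$, and the claim follows from \eqref{eqvanish}.

The same argument, applied to $T=S^\circ$, now shows that the restriction map
$$H^*(\Phi,\cL)\longrightarrow H^*(\Phi_{\eta_0},\cL)$$
is bijective. In particular $\Phi$ is connected and has the cohomology of a point. Finally, let $E$ be a torsor on $\Phi$ and let $\cL$ be the sheaf of free abelian groups on $E$. A section of $E$ over $\Phi_{\eta_0}$ extends to a section of $\cL$ over $\Phi$. The locus where this section is an element of $E$ is open and closed, hence is the whole of $\Phi$. So $E$ is trivial, and $\Phi$ is acyclic.
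\end{proof}

\subsection{Independence of the resolution}

\begin{theorem}\label{thinv}
Let $X$ be an integral separated Noetherian scheme and $Z\subset X$ a closed subset. Let $Y\to X$ and $Y'\to X$ be resolutions such that the reduced inverse images $D\subset Y$ and $D'\subset Y'$ of $Z$ are strict normal crossings divisors. Then $\Delta(D)$ and $\Delta(D')$ are homotopy equivalent.
\end{theorem}

\begin{proof}
Let $\cI$ be the ideal of $Z$. Let $\cJ$ be a nonzero coherent ideal on $X$ such that both resolutions are isomorphisms outside the zero locus of $\cJ$. For $C<\infty$, set
$$\Lambda_C=\{v\in V(X)\,;\,v(\cI)=1,\ v(\cJ)\leq C\}.$$
By the valuative criterion of properness, the inverse image of $\Lambda_C$ in $V(Y)$ maps bijectively onto $\Lambda_C$, hence homeomorphically. Define $L_C\subseteq V(Y)$ as above, by means of $D$ and $\cJ\cO_Y$. The ideals $\cI\cO_Y$ and $\cO(-D)$ have the same radical, so there is an $N$ such that $N^{-1}v(D)\leq v(\cI)\leq Nv(D)$ on $V(Y)$. Rescaling therefore provides embeddings
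\begin{equation}\label{eqnest}
L_C\subseteq\Lambda_{NC}\subseteq L_{N^2C}.
\end{equation}
The same is true of the spaces $L'_C$ attached to $(Y',D')$. We can thus find arbitrarily large constants $C_1,\dots,C_4$ such that
$$L_{C_1}\subseteq L'_{C_2}\subseteq L_{C_3}\subseteq L'_{C_4}.$$
By Proposition~\ref{propskel}, the inclusions $L_{C_1}\subseteq L_{C_3}$ and $L'_{C_2}\subseteq L'_{C_4}$ are equivalences, since they commute with $\rho$ and $\rho'$ respectively. So $L_{C_1}\subseteq L'_{C_2}$ is an equivalence as well. The composite
$$\Delta(D)\xrightarrow{\ s\ }L_{C_1}\subseteq L'_{C_2}\xrightarrow{\ \rho'\ }\Delta(D')$$
is then an equivalence between finite cell complexes, and Lemma~\ref{lemtop}~(iii) applies.
\end{proof}

The homotopy equivalence just obtained is canonical: it sends a point of $\Delta(D)$ to the normalised values, on the components of $D'$, of the corresponding monomial valuation.

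\subsection{Quotient singularities}

We shall use the following theorem of Floyd (see \cite[Ch.~III, \S7]{Bre}): if a finite group acts on a compact Hausdorff space which has the integral \v{C}ech cohomology of a point, then the orbit space has the integral \v{C}ech cohomology of a point.

\begin{theorem}\label{thquot}
Let $G$ be a finite group acting on a regular local ring $A$ of positive dimension. Assume that $A^G$ is Noetherian. Let $Y\to\Spec(A^G)$ be a resolution whose reduced closed fibre $D$ is a strict normal crossings divisor. Then $\Delta(D)$ is contractible.
\end{theorem}

\begin{proof}
We keep the notation of the previous proof, with $X=\Spec(A^G)$ and $Z$ its closed point. For large $C$, the compact space
$$M_C=\{v\in V(A)\,;\,v(\m)=1,\ v(\cJ A)\leq C\}$$
is contractible, by Corollary~\ref{corlink}. It is stable under $G$ and contains the fixed point $\ord_\m$.

Every semivaluation of $A^G$ extends to $A$, and $G$ permutes its extensions transitively. Indeed $G$ is transitive on the primes above a given prime, the residue extensions are normal, and each decomposition group surjects onto the group of automorphisms of the corresponding residue extension. As $\cI A$ is $\m$-primary, restriction and rescaling embed $M_C/G$ into some $\Lambda_{C'}$, and every $\Lambda_{C''}$ is contained in the image of some $M_C/G$. In view of \eqref{eqnest}, the identity map $\rho\circ s$ of $\Delta(D)$ factors through $M_C/G$ for large $C$.

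By Floyd's theorem, $\Delta(D)$ therefore has the integral cohomology of a point. Let $E$ be a torsor on $M_C/G$. Its inverse image on $M_C$ has a section. This section is $G$-invariant, because $M_C$ is connected and contains a fixed point, so that $E$ is trivial. It follows that every torsor on $\Delta(D)$ is trivial. A simply connected finite complex with the integral cohomology of a point is contractible.
\end{proof}

\section{Witt vectors and generic lifts}\label{secwitt}

It remains to prove Theorem~\ref{thlocal} when $k$ has characteristic $p>0$. As noted in \S\ref{seclocal}, we may assume that $A$ is complete. In \S\ref{sslifts} we define a compact space $\cT$ of semivaluations on a polynomial ring over $k$. We construct a continuous surjection $\mu\colon\cT\to V$ in \S\ref{ssuntilt}, and a continuous section of $\mu$ in \S\ref{ssgeneric}. The theorem is deduced in \S\ref{ssproof}.

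\subsection{Homomorphisms to Witt rings}\label{sslifts}

Let $C_k$ be a Cohen ring of $k$ and $B=C_k[[z_1,\dots,z_n]]$. By Cohen's structure theorem \cite[\S29]{Mat}, there is a surjection $B\to A$ which induces the identity on $k$ and sends $z_i$ to $z_i$. Its kernel contains an element
$$\xi=p-f,\qquad f\in(z_1,\dots,z_n)B.$$
Since $B/\xi B$ is regular of dimension $n$, we have $A=B/\xi B$.

Let $(t_\lambda)$ be a family of elements of $C_k$ which lifts a $p$-basis of $k$. It has the following property.
\begin{itemize}
\item[($*$)] Let $R$ be a ring in which $p$ is nilpotent and $\mathfrak n\subset R$ a nilpotent ideal. A homomorphism $C_k\to R/\mathfrak n$ lifts uniquely to $R$ once lifts of the images of the $t_\lambda$ have been chosen.
\end{itemize}
Indeed, one reduces to the case where $\mathfrak n^2=p\mathfrak n=0$. A lift exists because $C_k$ is $p$-adically formally smooth over $\Z$ \cite[\S\S28--29]{Mat}. The lifts form a torsor under the derivations of $k$ into $\mathfrak n$, and such a derivation is freely determined by its values on a $p$-basis \cite[\S26]{Mat}.

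Introduce the polynomial ring
$$P=k\bigl[X_{ij}\ (1\leq i\leq n,\ j\geq0),\ T_{\lambda j}\ (j\geq1)\bigr].$$
Let $R$ be a perfect $\F_p$-algebra which is separated and complete with respect to a finitely generated ideal $J$. Every element of $W(R)$ is uniquely of the form $\sum_{j\geq0}[y_j]p^j$, and we call the $y_j$ its coefficients. We give $W(R)=\varprojlim W_m(R/J^N)$ the inverse limit topology. A homomorphism $a\colon B\to W(R)$ will be called \emph{adic} if the constant coefficients of the $a(z_i)$ belong to $J$. Such an $a$ defines a homomorphism $e_a\colon P\to R$, which is induced by $a$ modulo $p$ on $k$, and which sends $X_{ij}$ and $T_{\lambda j}$ to the $j$th coefficients of $a(z_i)$ and $a(t_\lambda)$.

\begin{lemma}\label{lemlift}
\begin{enumerate}
\item[(i)] The map $a\mapsto e_a$ is a bijection from the adic homomorphisms $B\to W(R)$ onto the homomorphisms $P\to R$ which send the $X_{i0}$ into $J$.
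\item[(ii)] Let $a$ be adic, and choose elements of $W(R)$ congruent to the $a(z_i)$ and to the $a(t_\lambda)$ modulo $a(\xi)$. There is a unique adic homomorphism which takes these values on the $z_i$ and the $t_\lambda$, and which is congruent to $a$ modulo the closure of $a(\xi)W(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $W_m(R/J^N)$, every element whose constant coefficient belongs to $J$ is nilpotent. This applies to $p$, to the $a(z_i)$ and to $a(\xi)$. An adic homomorphism is thus the same as a homomorphism $C_k\to W(R)$ together with $n$ elements whose constant coefficients lie in $J$. Now (i) follows from ($*$) applied to the ideal $(p)$ of the rings $W_m(R)$, and (ii) from ($*$) applied to the ideal $(a(\xi))$ of the rings $W_m(R/J^N)$.
\end{proof}

Let $\Pi$ be the completion of the perfection of $P$ with respect to $(X_{10},\dots,X_{n0})$. It is a perfect ring. Let $\alpha\colon B\to W(\Pi)$ be the adic homomorphism corresponding to $P\to\Pi$; all adic homomorphisms are deduced from $\alpha$ by functoriality. We set
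$$\cT=\{\beta\in V(P)\,;\,\beta(X_{ij})\geq\beta(X_{i0})\geq1\text{ for all }i,j\}.$$
This is a compact space. Every $\beta\in\cT$ extends uniquely to $\Pi$, and the extension is continuous and order-preserving as a function of $\beta$.

By a \emph{test field} we mean an algebraically closed field, complete for a valuation with value group $\R$, whose residue characteristic is $p$. We denote its valuation by $\nu$. If $F$ is a test field of characteristic $p$, we let $\varpi\in F$ denote an element of valuation $1$, and we take $J=\varpi\cO_F$.

A homomorphism $a\colon B\to W(\cO_F)$ is \emph{admissible} if each $a(z_i)$ is the product of a unit and of a Teichm\"uller lift $[x_i]$ with $1\leq\nu(x_i)\leq\infty$. It amounts to the same to say that $a$ is adic and that $\beta_a=\nu\circ e_a$ belongs to $\cT$. By Lemma~\ref{lemlift}~(i), every point of $\cT$ is of the form $\beta_a$.

\subsection{Untilting}\label{ssuntilt}

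Call an element of $W(\cO_F)$ \emph{distinguished} if it is congruent to $p$ modulo $[\varpi]$. If one distinguished element divides another, the quotient is a unit, as one sees in the Witt ring of the residue field. We need the following facts, for which see \cite[Ch.~2]{FF} or \cite[\S1]{Ked2}.
\begin{itemize}
\item[(a)] If $\eta$ is distinguished, then $\eta W(\cO_F)$ is closed, and $W(\cO_F)/\eta$ is the valuation ring of a test field $F^\sharp$. The projection $\theta$ satisfies $\nu(\theta[x])=\nu(x)$.
\item[(b)] Every test field $K$ has a tilt $K^\flat$, which is a test field of characteristic $p$. There is a homomorphism $\theta\colon W(\cO_{K^\flat})\to\cO_K$ such that $x\mapsto\theta[x]$ is surjective and preserves valuations. Its kernel is closed, and is generated by any distinguished element that it contains.
\item[(c)] An isometric embedding $F^\sharp\to K$ induces an isometric embedding $F\to K^\flat$ compatible with the maps $\theta$.
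\end{itemize}
We allow $F^\sharp$ and $K$ to have characteristic $p$. In that case $F^\sharp=F$, $K^\flat=K$, and the assertions are trivial.

If $a$ is admissible, then $a(f)\in[\varpi]W(\cO_F)$, so that $a(\xi)$ is distinguished. The homomorphism $A=B/\xi\to W(\cO_F)/a(\xi)$ therefore defines a semivaluation $\mu(a)$ of $A$. It satisfies
\begin{equation}\label{eqweights}
\mu(a)(z_i)=\beta_a(X_{i0}),
\end{equation}
and in particular it belongs to $V$. The proof of the next lemma adapts Kedlaya's division procedure \cite{Ked1,Ked2}.

\begin{lemma}\label{lemapprox}
For $g\in A$ and $N\geq0$, there exists $g_N\in\Pi$ such that, for every admissible $a$,
$$\min(\mu(a)(g),N)=\min(\beta_a(g_N),N).$$
\end{lemma}

\begin{proof}
Let $\tilde g\in B$ lift $g$. Define elements of $W(\Pi)$ by $y^{(0)}=\alpha(\tilde g)$ and
$$y^{(m)}=[g_m]+p\,y'_m,\qquad y^{(m+1)}=[g_m]+\alpha(f)\,y'_m.$$
The $y^{(m)}$ are all congruent modulo $\alpha(\xi)$. Fix $a$, and denote by the same letters the images of these elements in $W(\cO_F)$ and in $\cO_F$. Thus $\mu(a)(g)=\nu(\theta y^{(m)})$ for all $m$.

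For $y\in W(\cO_F)$, let $\omega(y)$ be the infimum of the valuations of its coefficients. One has $\omega(y)\geq\nu(x)$ if and only if $[x]$ divides $y$. Hence $\omega$ is ultrametric and satisfies $\omega(yy')\geq\omega(y)+\omega(y')$. Moreover $\nu(\theta y)\geq\omega(y)$ and $\omega(a(f))\geq1$. At step $m$, there are two possibilities.

If $\nu(g_m)<\omega(y'_m)+1$, then $y^{(m+1)}$ is the product of $[g_m]$ and a unit. So $\mu(a)(g)=\nu(g_m)=\nu(g_{m+1})\leq\omega(y'_{m+1})$, and the same case occurs at all later steps.

Otherwise, $\omega(y^{(m+1)})\geq\omega(y'_m)+1\geq\omega(y^{(m)})+1$.

If the first case occurs for some $m<N$, then $\mu(a)(g)=\nu(g_N)$. If it does not, then $\omega(y^{(N)})\geq N$, and both $\mu(a)(g)$ and $\nu(g_N)$ are at least $N$.
\end{proof}

\begin{proposition}\label{propmu}
The rule $\beta_a\mapsto\mu(a)$ defines a continuous order-preserving surjection $\mu\colon\cT\to V$. For $w\in[1,\infty]^n$, it sends the monomial semivaluation of $P$ with weights $w_i$ on the $X_{ij}$ and $0$ on the $T_{\lambda j}$ to $v_w$.
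\end{proposition}

\begin{proof}
By Lemma~\ref{lemapprox}, the map is well defined, continuous and order-preserving. Any $v\in V$ is induced by a homomorphism $\gamma\colon A\to\cO_K$, for some test field $K$. By ($*$) and a passage to the limit, the composite $C_k\to A\to\cO_K$ lifts to $W(\cO_{K^\flat})$. Extend this lift to $a\colon B\to W(\cO_{K^\flat})$ by $a(z_i)=[x_i]$, where $\theta[x_i]=\gamma(z_i)$. Then $a$ is admissible and $\theta\circ a$ induces $\gamma$. By (b), the element $a(\xi)$ generates the kernel of $\theta$, so that $\mu(a)=v$.

Suppose now that $\beta_a$ is the monomial semivaluation of the statement. Write $g\in A$ as in Lemma~\ref{lemmono}, and lift the $c_I$ to units of $B$, so as to obtain a lift $\tilde g$ of $g$. Then $\omega(a(\tilde g))\geq v_w(g)$, and the constant coefficient of $a(\tilde g)$ has valuation exactly $v_w(g)$. Hence $a(\tilde g)$ is a unit multiple of the Teichm\"uller lift of this coefficient, and $\mu(a)(g)=v_w(g)$.
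\end{proof}

\subsection{The generic lift}\label{ssgeneric}

The lift used in the last proof depends on choices. We remove the dependence by adding a generic multiple of $a(\xi)$.

\begin{proposition}\label{propsection}
The map $\mu\colon\cT\to V$ has a continuous section.
\end{proposition}

\begin{proof}
We shall construct a continuous map $\tau\colon\cT\to\cT$ which satisfies $\mu\circ\tau=\mu$ and is constant on the fibres of $\mu$. This suffices. Indeed $\mu$ is a quotient map, being a continuous surjection of compact Hausdorff spaces, so $\tau=\sigma\circ\mu$ for a continuous map $\sigma$, which is then a section.

Let the index $\ell$ range over the indices $i$ and $\lambda$, and introduce variables $c_{\ell j}$ for $j\geq0$. For a pair $(R,J)$ as in \S\ref{sslifts}, let $R\langle c\rangle$ be the $J$-adic completion of $R[c_{\ell j}^{1/p^\infty}]$, and put $c_\ell=\sum_j[c_{\ell j}]p^j$. By Lemma~\ref{lemlift}~(ii), every adic $a\colon B\to W(R)$ gives rise to a unique adic $a'\colon B\to W(R\langle c\rangle)$ which is congruent to $a$ modulo the closure of $(a(\xi))$ and satisfies
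\begin{equation}\label{eqgeneric}
a'(z_i)=a(z_i)\bigl(1+a(\xi)c_i\bigr),\qquad a'(t_\lambda)=a(t_\lambda)+a(\xi)c_\lambda.
\end{equation}
The formation of $a'$ is functorial.

For $\beta\in\cT$, let $\beta^+$ be the Gauss extension of $\beta$ to $\Pi\langle c\rangle$, with weight $0$ on all the $c_{\ell j}$. It depends continuously on $\beta$. Define
$$\tau(\beta)=\beta^+\circ e_{\alpha'}\in V(P).$$
The map $\tau$ is continuous. If $a\colon B\to W(\cO_F)$ is admissible, then $\tau(\beta_a)$ is the inverse image by $e_{a'}$ of the Gauss valuation of $\cO_F\langle c\rangle$. Embed $\cO_F\langle c\rangle$ isometrically into the valuation ring of a test field $F'$, and regard $a$ and $a'$ as taking values in $W(\cO_{F'})$. Since the $1+a(\xi)c_i$ are units, $a'$ is admissible, and $\tau(\beta_a)=\beta_{a'}$ belongs to $\cT$. By (a), the maps $a$ and $a'$ are congruent modulo $a(\xi)$. In particular $a(\xi)$ divides $a'(\xi)$. Both being distinguished, they generate the same ideal, whence $\mu(a')=\mu(a)$. Thus $\mu\circ\tau=\mu$.

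Now let $a_1$ and $a_2$ be admissible, with $\mu(a_1)=\mu(a_2)=v$. The two untilts are valued extensions of the residue field of the support of $v$, so they embed isometrically over that field into a common test field $K$. By (c), we may assume that $a_1$ and $a_2$ both take values in $W(\cO_F)$, where $F=K^\flat$, and that $\theta\circ a_1=\theta\circ a_2$. The kernel of $\theta$ is generated by $\eta=a_1(\xi)$, and $a_2(\xi)=u\eta$ for a unit $u$. There exist $d_i,d_\lambda\in W(\cO_F)$ such that
$$a_2(z_i)=a_1(z_i)(1+\eta d_i),\qquad a_2(t_\lambda)=a_1(t_\lambda)+\eta d_\lambda.$$
This is clear for $t_\lambda$. If $v(z_i)=\infty$, both $a_1(z_i)$ and $a_2(z_i)$ vanish, and we take $d_i=0$. If $v(z_i)<\infty$, they are unit multiples of Teichm\"uller lifts of the same valuation, so they differ by a unit, and $\theta$ sends this unit to $1$.

Substituting into \eqref{eqgeneric}, we find
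$$a_2'(z_i)=a_1(z_i)(1+\eta\tilde c_i),\qquad a_2'(t_\lambda)=a_1(t_\lambda)+\eta\tilde c_\lambda,$$
where
$$\tilde c_i=d_i+u(1+\eta d_i)c_i,\qquad\tilde c_\lambda=d_\lambda+uc_\lambda.$$
Each substitution $c_\ell\mapsto\tilde c_\ell$ is affine and invertible over $W(\cO_F)$. Now $\cO_F[c_{\ell j}^{1/p^\infty}]$ represents the functor of families of Witt vectors on perfect $\cO_F$-algebras. There is therefore an $\cO_F$-automorphism $\phi$ of this ring such that $W(\phi)(c_\ell)=\tilde c_\ell$ for all $\ell$. It extends to $\cO_F\langle c\rangle$. It preserves the Gauss valuation, since the latter is determined by divisibility by the elements of $\cO_F$.

The homomorphisms $a_2'$ and $W(\phi)\circ a_1'$ agree on the $z_i$ and the $t_\lambda$, and both are congruent to $a_1$ modulo the closure of $(\eta)$. By Lemma~\ref{lemlift}~(ii) they are equal. Hence $e_{a_2'}=\phi\circ e_{a_1'}$, and $\tau(\beta_{a_2})=\tau(\beta_{a_1})$.
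\end{proof}

\subsection{Proof of Theorem~\ref{thlocal}}\label{ssproof}

For $\beta\in\cT$ and $t\in[0,\infty]$, let $h(\beta,t)$ be the semivaluation $\beta_r$ of \eqref{eqball}, where $r$ takes the value $\beta(X_{i0})+t$ on the variables $X_{ij}$ and the value $t$ on the variables $T_{\lambda j}$. By Lemma~\ref{lemball}, this defines a continuous map $h\colon\cT\times[0,\infty]\to\cT$ which does not change the values of the $X_{i0}$. Moreover $h(\beta,t)\leq\beta=h(\beta,\infty)$, and $h(\beta,0)$ is the monomial semivaluation with weights $\beta(X_{i0})$ on the $X_{ij}$ and $0$ on the $T_{\lambda j}$.

Let $\sigma\colon V\to\cT$ be the section given by Proposition~\ref{propsection}, and set
$$H(v,t)=\mu\bigl(h(\sigma(v),t)\bigr).$$
The map $H$ is continuous and $H(v,\infty)=v$. The equality $w(H(v,t))=w(v)$ follows from \eqref{eqweights}. Finally, Proposition~\ref{propmu} shows that $H(v,t)\leq v$ and that $H(v,0)=v_{w(v)}$. \qed

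\end{document}
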